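\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\qb}{\overline{\bf Q}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\ab}{\mr{ab}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Out}{Out}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\baselinestretch}{1.2}
\numberwithin{equation}{section}

\begin{document}

\title{A Torelli theorem in Iwasawa theory\\ and the rigidity of pro-$p$ Galois groups}
\author{Claude}
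\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a number field containing the $p$th roots of unity, let $S$ be a finite set of primes containing those over $p$, and let $G$ be the Galois group of the maximal pro-$p$ extension of $F$ unramified outside $S$. Suppose that no decomposition group is open in $G$. We prove that the finitely presented pro-$p$ group $G$ determines $F$ and $S$, that its outer automorphisms are exactly the automorphisms of $(F,S)$, and that it is not the pro-$p$ completion of any finitely generated group. For odd $p$, the last two statements fail in every excluded case. The main step is a Torelli theorem: under a numerical condition on the primes over $p$, a number field is determined by the Iwasawa module of one sufficiently general $\zp$-extension, together with its inertia submodules. The proofs rely on the algebraic independence of $p$-adic logarithms, recently announced by OpenAI.
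\end{abstract}

\section{Introduction}

Our aim is to recover a number field from its Iwasawa theory at a single prime $p$. Iwasawa compared class groups in a $\zp$-extension with the torsion points of a Jacobian. With Leopoldt's conjecture in view, Khare and Wintenberger \cite{kw} carried the comparison over to ray class groups and generalized Jacobians, and Sharifi \cite{sharifi} proved the reciprocity law that they predicted. Leopoldt's conjecture, which gives the ranks of the ray class groups of conductor $p^{\infty}$, is now a consequence of the following theorem \cite[Theorem 1.1]{oai}. We fix an embedding of $\qb$ in $\qb_p$ and normalize the logarithm by $\log_p p = 0$.

\begin{theorem}[OpenAI] \label{logs}
If $a_1, \ldots, a_m \in \qb^{\times}$ and the numbers $\log_p a_i$ are linearly independent over $\Q$, then they are algebraically independent over $\Q$.
\end{theorem}

This statement is also known as the weak $p$-adic Schanuel conjecture \cite[Conjecture 3.10]{cm}. Its proof is in a recent preprint, and we use it as a black box. All of our main results depend on it.

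Once the ranks are known, it is natural to ask whether the analogues of the Jacobian and of the pro-$p$ fundamental group determine the field. We begin with the fundamental group.

Let $p$ be any prime, let $F$ be a number field containing $\mu_p$, and let $S$ be a finite set of finite primes of $F$ containing those over $p$. Let $\Omega$ be the maximal pro-$p$ extension of $F$ unramified outside $S$. (We never impose a condition at archimedean places.) The pro-$p$ group $G = \Gal(\Omega/F)$ is finitely presented. The following terminology is that of Wingberg \cite{wingberg}.

\begin{definition}
The pair $(F,S)$ is of \emph{global type} if no decomposition group at a prime over $p$ is open in $G$.
\end{definition}

For odd $p$, this holds if and only if every prime over $p$ splits in some cyclic degree $p$ extension of $F$ in $\Omega$; see Lemma \ref{half}. It holds, for instance, if $p$ divides the $S$-class number or if $|S| \ge r_2(F)+3$. When it fails and $p$ is odd, $G$ is known to be a free product of local Galois groups and a free group \cite[Section 10.9]{nsw}, so that $G$ depends only on a short list of integers. Groups of global type behave in the opposite way.

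\begin{theorem} \label{rigid}
Let $(F,S)$ be of global type, and let $(F',S')$ be any pair as above, with extension $\Omega'$ and group $G'$. For every isomorphism $\sigma \colon G \to G'$ of pro-$p$ groups, there is a unique field isomorphism $\alpha \colon \Omega \to \Omega'$ such that $\sigma(g) = \alpha g \alpha^{-1}$ for all $g \in G$. It carries $F$ to $F'$ and $S$ to $S'$. In particular, $\Out(G)$ is the group of automorphisms of $F$ that preserve $S$.
\end{theorem}

For example, take $p$ odd, $F = \Q(\mu_p)$, and $S$ consisting of the prime over $p$. If $p$ is regular, then $G$ is free. If $p$ is irregular, then $\Out(G) \cong (\Z/p\Z)^{\times}$. For $p = 2$ the hypothesis on roots of unity is empty, and $(F,S)$ is of global type once $S$ contains the primes over $2$, $7$, and $17$. Thus \emph{every number field is determined by the Galois group of its maximal pro-$2$ extension unramified outside $2$, $7$, and $17$}.

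The pro-$p$ fundamental group of a complex curve and the maximal pro-$p$ Galois group of a local field containing $\mu_p$, for $p$ odd, both have finite presentations in which the relations are ordinary words. One might hope for such a presentation of $G$, as the analogy with $3$-manifolds also suggests. In global type there is none.

\begin{theorem} \label{nodiscrete}
If $(F,S)$ is of global type, then $G$ is not the pro-$p$ completion of a finitely generated group.
\end{theorem}

Together, the two theorems give a sharp dichotomy.

\begin{corollary} \label{dichotomy}
For odd $p$, the following are equivalent:
\begin{enumerate}
\item[(a)] the pair $(F,S)$ is of global type,
\item[(b)] the group $\Out(G)$ is finite,
\item[(c)] the group $G$ is not the pro-$p$ completion of a finitely generated group.
\end{enumerate}
\end{corollary}

Theorem \ref{nodiscrete} also rules out a literal analogue of Riemann's existence theorem for rings of $S$-integers in which a rational prime is invertible.

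\begin{corollary} \label{profinite}
Let $K$ be any number field and $S$ a finite set of primes containing those over some rational prime. The Galois group of the maximal extension of $K$ unramified outside $S$ is not the profinite completion of a finitely generated group.
\end{corollary}

These results come from a statement about the analogue of the generalized Jacobian. Let $F$ now be an arbitrary number field, of degree $n = r_1 + 2r_2$, and set
$$
s(F) = \sum_{v \mid p} [F_v:\qp]^2.
$$
Let $F_{\infty}/F$ be a $\zp$-extension with group $\Gamma$, and let $\X_{\infty}$ be the Galois group of the maximal abelian pro-$p$ extension of $F_{\infty}$ unramified outside $p$. For $v \mid p$, let $I_v$ be the closed subgroup of $\X_{\infty}$ generated by the inertia groups over $v$. It is a submodule over $\Lambda = \zp[[\Gamma]]$, and dividing by it removes $v$ from the conductor. We call $F_{\infty}/F$ \emph{primitive} if it is not the compositum of $F$ with a $\zp$-extension of a proper subfield.

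\begin{theorem} \label{torelli}
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $F_{\infty}/F$ is primitive and $s(F) \le r_2(r_1+r_2)$,
\item[(ii)] $F_{\infty}/F$ is cyclotomic, the Galois closure of $F$ has group $S_n$ with $n \ge 5$, and $s(F) \le r_2(r_1+r_2-1)$.
\end{enumerate}
Let $F'_{\infty}/F'$ be a $\zp$-extension of any number field, with Galois group identified with $\Gamma$. If there is a $\Lambda$-linear isomorphism $\X_{\infty}[1/p] \to \X'_{\infty}[1/p]$ taking each $I_v[1/p]$ onto some $I'_{v'}[1/p]$, then there is a $\Gamma$-equivariant field isomorphism $F_{\infty} \to F'_{\infty}$. It is unique up to $\Gamma$.
\end{theorem}

If $p$ splits completely in $F$, the inequality in (i) says just that $r_2 \ge 2$. Some hypothesis is needed, as $\X_{\infty}[1/p] = 0$ for every totally real $p$-rational field.

We should say how this relates to earlier work. The theorem of Neukirch and Uchida recovers a number field from its absolute Galois group \cite[Chapter XII]{nsw}. Shimizu \cite{shimizu} has versions in which ramification is confined to suitable sets of positive density, and Karshon and Shusterman \cite{ks} treat the maximal pro-$\ell$ extension of $F(\mu_{\infty})$. For finite $S$, Ivanov \cite{ivanov} recovers decomposition groups in the full profinite Galois group when the cyclotomic character is given. The idea of applying Theorem \ref{logs} to the pro-$p$ anabelian geometry of number fields appears in the recent preprint \cite{complex}, where auxiliary primes away from $p$ are used. Here $S$ is finite and may contain only the primes over $p$.

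That Theorem \ref{logs} puts global units in general position is an observation of Calegari and Mazur \cite{cm}, and Prasad and Rapinchuk \cite{pr} use Schanuel's conjecture in a similar way to recover arithmetic data from lengths of geodesics. Our treatment of decomposition groups adapts Neukirch's argument with Brauer groups. It is guided by Johannson's theorem that the fundamental group of an acylindrical $3$-manifold determines its peripheral subgroups.

Section \ref{sectorelli} proves Theorem \ref{torelli} by counting transcendence degrees. Section \ref{secdecomp} shows that the decomposition groups over $p$ can be read off from $G$. Section \ref{secproofs} proves the remaining results.

\section{The Torelli theorem} \label{sectorelli}

We shall prove a form of Theorem \ref{torelli} that involves only characters of finite order, since that is the form needed later. No roots of unity are assumed in this section.

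Set $C = \qb_p$, and regard all number fields as subfields of $\qb \subset C$. We write $G_F$ for the absolute Galois group of $F$. For a finitely generated module $A$ over $\Z$ or $\zp$, we write $A_C$ for its extension of scalars to $C$. An Artin representation $V$ of $G_{\Q}$ will have coefficients in $\qb$. We let $d^{\pm}(V)$ be the dimensions of the eigenspaces of a complex conjugation on $V$, and we set $V^* = \Hom_{\qb}(V,C)$.

Let $\mc{E} = \qb^{\times} \otimes_{\Z} \qb$, with $G_{\Q}$ acting on the first factor, and let $\mc{U} \subset \mc{E}$ be the span of the algebraic units. The logarithm extends to a $\qb$-linear map $\ell \colon \mc{E} \to C$. The space $\mc{E}$ is the direct sum of its isotypic components. For a nontrivial irreducible Artin representation $V$, let $k_V$ be the subfield of $C$ generated over $\qb$ by the images under $\ell$ of all isotypic components other than that of $V$.

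\begin{lemma} \label{generic}
Let $V$ be nontrivial and irreducible, with basis $e_1, \ldots, e_d$. If $f_1, \ldots, f_r$ are linearly independent in $\Hom_{G_{\Q}}(V,\mc{E})$, then the $rd$ numbers $\ell(f_i(e_j))$ are algebraically independent over $k_V$.
\end{lemma}

\begin{proof}
The kernel of $\log_p$ on $\qb^{\times} \otimes \Q$ is the line spanned by $p$. By Theorem \ref{logs} and a linear change of variables, elements of $\mc{E}$ that are linearly independent modulo $p \otimes \qb$ have algebraically independent images under $\ell$. By Schur's lemma, the $f_i(e_j)$ are linearly independent elements of the $V$-isotypic component. They remain independent modulo the sum of the other components, and that sum contains $p \otimes \qb$.
\end{proof}

For any Artin representation $V$, let $W(V) \subset V^*$ be the $C$-span of the maps $\ell \circ f$ for $f \in \Hom_{G_{\Q}}(V,\mc{U})$. This construction respects direct sums. If $V$ has no invariants, then $\Hom_{G_{\Q}}(V,\mc{U})$ has dimension $d^+(V)$ by Dirichlet's unit theorem. Applying Lemma \ref{generic} to the constituents of $V$, we get
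\begin{equation} \label{leo}
\dim W(V) = d^+(V).
\end{equation}
This is Leopoldt's conjecture. Consequently, the space $\mc{H}(F)$ of continuous homomorphisms $G_F \to \qp$ has dimension $r_2(F)+1$.

The restriction maps among the spaces $\mc{H}(F)$ are injective. The group $G_{\Q}$ acts on their union, and the invariants of $G_F$ are $\mc{H}(F)$. An isomorphism $\alpha \colon F \to F'$ therefore induces an isomorphism $\alpha_* \colon \mc{H}(F) \to \mc{H}(F')$. We call $\lambda \in \mc{H}(F)$ \emph{primitive} if its stabilizer is $G_F$, which agrees with the usage in the introduction. The elements that are not primitive form the union of the finitely many spaces $\mc{H}(F_0)$ with $F_0 \subsetneq F$. For $n = [F:\Q]$, these satisfy
\begin{equation} \label{subfield}
\dim \mc{H}(F_0) \le n/4 + 1.
\end{equation}

Fix a primitive $p^j$th root of unity $\zeta_j$ for each $j \ge 1$. Given $\lambda \in \mc{H}(F)$ with image $\zp$, set $\psi_j = \zeta_j^{\lambda}$ and $V_j = \Ind_{G_F}^{G_{\Q}} \psi_j$. If $N$ is a Galois number field containing $F$, then
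\begin{equation} \label{mackey}
V_j|_{G_N} \cong \bigoplus_{g \in G_{\Q}/G_F} \zeta_j^{g\lambda}.
\end{equation}
When $\lambda$ is primitive and $j$ is large, these characters are distinct, so $V_j$ is irreducible.

Let $\psi = \psi_j$ and $V = V_j$, and let $M$ be the fixed field of $\ker \psi$. Let $\X_M$ be the Galois group of the maximal abelian pro-$p$ extension of $M$ unramified outside $p$. We denote by $\X(\psi)$ the $\psi$-eigenspace of $(\X_M)_C$. For a prime $v \mid p$ of $F$, we denote by $I_v(\psi)$ the $\psi$-eigenspace of the span of the inertia groups over $v$.

Class field theory describes these spaces as follows. We identify $V^*$ with the functions $\phi \colon G_{\Q} \to C$ such that $\phi(gh) = \psi(h)\phi(g)$ for $h \in G_F$. Let $V_v^*$ consist of the functions supported on those $g$ for which $g|_F \colon F \to C$ induces $v$. It is defined over $\qb$ and has dimension $[F_v:\qp]$. The logarithm identifies $V_v^*$ with the $\psi$-eigenspace of the local units of $M$ over $v$, with scalars extended to $C$. Frobenius reciprocity identifies the $\psi$-eigenspace of $M^{\times} \otimes \qb$ with $\Hom_{G_{\Q}}(V,\mc{E})$, and if $u$ corresponds to $f$, then $\ell \circ f$ is the function $g \mapsto \ell(gu)$. As the class group of $M$ is finite, we obtain an exact sequence
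\begin{equation} \label{cft}
0 \to W(V) \to \bigoplus_{v \mid p} V_v^* \xrightarrow{q} \X(\psi) \to 0, \qquad q(V_v^*) = I_v(\psi).
\end{equation}

We call the tuple $(\X(\psi), (I_v(\psi))_{v \mid p})$ the \emph{configuration} of $\psi$. We say that it is \emph{defined over} a subfield $k$ of $C$ if $\X(\psi)$ has a basis in which each $I_v(\psi)$ is spanned by vectors with coordinates in $k$. The point is that the configuration detects the large constituents of $V$.

\begin{proposition} \label{detect}
Let $V_0$ be a nontrivial irreducible Artin representation, and set $k = k_{V_0}$.
\begin{enumerate}
\item[(a)] If $V_0$ is not a constituent of $V$, then the configuration of $\psi$ is defined over $k$.
\item[(b)] If $V_0$ is a constituent of $V$ and $d^+(V_0)d^-(V_0) \ge s(F)$, then it is not defined over $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (a), the functionals spanning $W(V)$ take values in $k$, so the assertion follows from \eqref{cft}.

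In case (b), suppose that the configuration is defined over $k$. Choose $k$-rational bases of all of the $V_v^*$ and $I_v(\psi)$. The maps $V_v^* \to I_v(\psi)$ have at most $s(F)$ matrix entries in total. Unless $q = 0$, we can rescale $q$ so that one entry is $1$, without changing its kernel. Hence the subspace $W(V)$ of $V^*$ is defined over an extension $k'$ of $k$ of transcendence degree less than $s(F)$. So is its image $W(V_0)$ under the restriction map $V^* \to V_0^*$.

By Lemma \ref{generic}, the space $W(V_0)$ is the row space of a $d^+(V_0) \times \dim V_0$ matrix whose entries are algebraically independent over $k$. Its reduced echelon form therefore has $d^+(V_0)d^-(V_0)$ algebraically independent entries. These lie in $k'$, which is a contradiction.
\end{proof}

\begin{theorem} \label{finitetorelli}
Let $\lambda \colon G_F \to \zp$ and $\lambda' \colon G_{F'} \to \zp$ be continuous surjections, with associated characters $\psi_j$ and $\psi'_j$. Suppose that the $\zp$-extension defined by $\lambda$ satisfies (i) or (ii) of Theorem \ref{torelli}. Suppose also that for infinitely many $j$ there is a $C$-linear isomorphism $\X(\psi_j) \to \X(\psi'_j)$ taking each $I_v(\psi_j)$ onto some $I_{v'}(\psi'_j)$. Then there is a unique isomorphism $\alpha \colon F \to F'$ with $\alpha_*\lambda = \lambda'$.
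\end{theorem}

\begin{proof}
The map $\lambda$ vanishes on any complex conjugation in $G_F$, so $d^+(V_j) = r_1+r_2$ and $d^-(V_j) = r_2$. By \eqref{leo} and \eqref{cft}, the space $\X(\psi_j)$ has dimension $r_2(F)$. The same reasoning applies to $F'$, so $r_2(F') = r_2(F)$. This number is positive by either inequality on $s(F)$.

In case (i), take $j$ large and $V_0 = V_j$. In case (ii), the field $F$ contains no nontrivial abelian extension of $\Q$, so $\lambda$ extends to a surjection $G_{\Q} \to \zp$. We then take $V_0 = \mr{St} \otimes \psi_j$, where $\mr{St}$ is the standard $(n-1)$-dimensional representation of $S_n$. In both cases $V_0$ satisfies the hypothesis of Proposition \ref{detect}(b). Part (a), applied to $\psi'_j$, shows that $V_0$ is a constituent of $V'_j = \Ind_{G_{F'}}^{G_{\Q}} \psi'_j$ for infinitely many $j$.

Let $N$ be a Galois number field containing $F$ and $F'$. By \eqref{mackey}, for each such $j$ there is $g \in G_{\Q}/G_F$ with $g\lambda \equiv \lambda' \bmod p^j$ on $G_N$. Some $g$ occurs infinitely often, and for it we have $g\lambda = \lambda'$. In case (i), the stabilizer of $g\lambda$ is $G_{gF}$, so $F'$ contains $gF$.

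In case (ii), we have $\lambda' = \lambda$, so $\mr{St}$ is a constituent of $P = \Ind_{G_{F'}}^{G_{\Q}} 1$. Thus $G_{F'}$ is intransitive on the embeddings of $F$, and it stabilizes a set of $m$ of them with $1 \le m \le n/2$. Suppose that $m \ge 2$. Then $P$ contains the permutation representation on $m$-element subsets, which contains both $\mr{St}$ and the irreducible representation attached to the partition $(n-2,2)$. The latter is faithful, as $n \ge 5$, and complex conjugation is nontrivial in $S_n$. This gives
$$
r_2(F') = d^-(P) > d^-(\mr{St}) = r_2(F),
$$
which is false. So $m = 1$, and again $F' \supset gF$ for some $g$ with $g\lambda = \lambda'$.

Since $r_2(F') \ge [F':gF]\, r_2(F)$, we have $F' = gF$, and we take $\alpha = g|_F$. Uniqueness follows from primitivity in case (i), and in case (ii) from the fact that $F$ has no nontrivial automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torelli}]
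An isomorphism $\Gamma \cong \zp$ defines $\lambda$ and $\lambda'$. Let $M$ be the $j$th layer of $F_{\infty}/F$, and set $\Gamma_j = \Gal(F_{\infty}/M)$. In the exact sequence
$$
0 \to (\X_{\infty})_{\Gamma_j} \to \X_M \to \Gamma_j \to 0,
$$
the group $\Gamma$ acts trivially on the last term. It follows that $\X_{\infty} \otimes_{\Lambda,\psi_j} C = \X(\psi_j)$.

For a prime $w$ of $M$ over $v$, let $J_w \subset \X_M$ be its inertia group, and let $J_w^0$ be the kernel of $J_w \to \Gamma_j$. The image of $I_v$ in $\X_M$ is the sum of the $J_w^0$. The module $\bigoplus_{w \mid v} J_w/J_w^0$ is induced from a trivial module for the decomposition group of $v$ in $\Gal(M/F)$. It vanishes if $v$ is unramified in $F_{\infty}$. If $v$ is ramified, then $\psi_j$ is nontrivial on that decomposition group for large $j$, so the $\psi_j$-eigenspace vanishes. Hence the image of $I_v$ spans $I_v(\psi_j)$ for all large $j$.

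The same holds over $F'$, so Theorem \ref{finitetorelli} applies. The $\Gamma$-equivariant isomorphisms $F_{\infty} \to F'_{\infty}$ are exactly the extensions of the map $\alpha$ that it provides.
\end{proof}

We will need one variant of the last argument. The span of the decomposition groups over $v$ in $(\X_M)_C$, taken modulo the span of the inertia groups, is a quotient of the permutation module on the primes over $v$. This proves the following.

\begin{lemma} \label{decinert}
If $\psi$ is nontrivial on the decomposition group of $v$, then $I_v(\psi)$ is also the $\psi$-eigenspace of the span of the decomposition groups over $v$ in $(\X_M)_C$.
\end{lemma}

\section{The decomposition groups} \label{secdecomp}

We return to the pair $(F,S)$ with $\mu_p \subset F$ and to $G = \Gal(\Omega/F)$. A \emph{layer} is a finite extension $L$ of $F$ in $\Omega$. We write $U_L = \Gal(\Omega/L)$, and we let $S_L$ be the set of primes of $L$ over $S$. The field $\Omega$ is also the maximal pro-$p$ extension of $L$ unramified outside $S_L$. Inertia groups away from $p$ have finite image in $U_L^{\ab}$, so $(U_L^{\ab})_C = (\X_L)_C$ and $\mc{H}(L) = \Hom(U_L,\qp)$.

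Let $X$ be the set of primes of $\Omega$ over $S$. For $x \in X$ and a field $E$ between $F$ and $\Omega$, let $E_x$ be the union of the completions at $x$ of the layers in $E$. Let $\mc{G}_x$ be the Galois group of the maximal pro-$p$ extension $F_x(p)$ of $F_x$. It surjects onto the decomposition group $G_x \subset G$. For a local field $k$, we write $\widehat{k}^{\times}$ for the pro-$p$ completion of $k^{\times}$.

We use the following standard facts. The group $\mc{G}_x$ is torsion-free. The cohomology of a closed subgroup of $\mc{G}_x$ with coefficients in $\mu_p$ is that of its fixed field, and $H^2$ is nonzero if and only if the subgroup is open \cite[Sections 7.1 and 7.5]{nsw}. The cohomology of $U_L$ with $p$-primary coefficients agrees with that of the full Galois group of $L$ with ramification restricted to $S_L$ \cite[Section 10.4]{nsw}. Poitou--Tate duality and the global Euler characteristic formula \cite[Sections 8.6 and 8.7]{nsw} therefore apply to $U_L$.

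\begin{lemma} \label{half}
If $x \mid p$ and $G_x$ is open, then $[L_x:\qp] \ge \frac{1}{2}[L:\Q]$ for every totally imaginary layer $L$. If in addition $p$ is odd, then $G_x = G$.
\end{lemma}

\begin{proof}
The ratio $[L_x:\qp]/[L:\Q]$ does not increase as $L$ grows, so we may assume that $U_L \subset G_x$. By global and local class field theory, the rank of $U_L^{\ab}$ is then at least $\frac{1}{2}[L:\Q]+1$ and at most $[L_x:\qp]+1$. If $p$ is odd and $G_x \neq G$, then the prime below $x$ splits in a cyclic layer of degree $p$. For that layer the ratio is at most $1/3$, a contradiction.
\end{proof}

This justifies the criteria in the introduction. For odd $p$, Kummer theory shows that $G$ needs at least $r_2+|S|$ generators, whereas $\mc{G}_x$ needs at most $2r_2+2$. For $p = 2$, note that $2$ splits completely in $\Q(\sqrt{-7},\sqrt{17})$, so the ratio is at most $1/4$ in any layer containing that field.

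Assume from now on that $(F,S)$ is of global type. Call a layer $L$ of degree $n$ over $\Q$ \emph{large} if it is totally imaginary and $[L_w:\qp] \le n/20$ for every $w \mid p$. In particular, $n \ge 20$. Large layers exist, since we can choose a totally imaginary Galois layer with at least $20$ primes over each $v \mid p$. Any layer containing a large layer is large.

For $T \subset S_L$, let $\mc{H}_T(L)$ be the space of elements of $\mc{H}(L)$ that vanish on the decomposition groups at $T$. We use the exact sequence of class field theory
\begin{equation} \label{sunits}
(\mc{O}_{L,S}^{\times})_C \to \bigoplus_{w \in S_L} (\widehat{L}_w^{\times})_C \to (U_L^{\ab})_C \to 0.
\end{equation}

\begin{lemma} \label{twoprimes}
Let $L$ be large, and let $T \subset S_L$ have at most two elements. The primitive elements of $\mc{H}_T(L)$ form the complement of finitely many proper subspaces. Let $\lambda$ be one with image $\zp$, let $\psi = \psi_j$ with $j$ sufficiently large, and let $M$ be the fixed field of $\ker \psi$. Choose a prime $\tilde{w}$ of $M$ over each $w \in T$, so that $M_{\tilde{w}} = L_w$.
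\begin{enumerate}
\item[(a)] The map $\bigoplus_{w \in T} (\widehat{M}_{\tilde{w}}^{\times})_C \to (U_M^{\ab})_C$ is injective.
\item[(b)] If $w \in T$ lies over $p$, then the $\psi$-eigenspace of $(\mc{O}_{M,S}^{\times})_C$ surjects onto $(\widehat{M}_{\tilde{w}}^{\times})_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each prime of $T$ imposes at most $n/20+1$ conditions on $\mc{H}(L)$. Hence
$$
\dim \mc{H}_T(L) \ge 2n/5 - 1 > n/4+1,
$$
and the first assertion follows from \eqref{subfield}. Take $j$ so large that $V = \Ind_{G_L}^{G_{\Q}} \psi$ is irreducible.

Let $(a_w)_{w \in T}$ lie in the kernel in (a). By \eqref{sunits} for $M$, there is $u \in (\mc{O}_{M,S}^{\times})_C$ with image $a_w$ at each $\tilde{w}$ and image zero at all other primes of $S_M$. Its $\psi$-component $u_{\psi}$ has zero valuation away from $T$. Since $T$ splits completely in $M$, the $\psi$-eigenspace of the $T$-units of $M$ has dimension $n/2+|T|$.

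Choose a $\qb$-basis $(u_i)$ of this eigenspace. Form the matrix $(\ell(gu_i))$, where $g$ runs over representatives of the cosets in $G_{\Q}/G_L$ that induce primes outside $T$. It has at most $n/2+2$ rows and at least $9n/10$ columns, and its entries are algebraically independent by Lemma \ref{generic}. Its rows are therefore linearly independent over $C$. The coordinates of $u_{\psi}$ give a linear relation among the rows, so $u_{\psi} = 0$. The image of $u_{\psi}$ at $\tilde{w}$ is $a_w/[M:L]$, and (a) follows.

For (b), use instead a basis of the $\psi$-eigenspace of the units and those $g$ that induce $w$. The resulting matrix has $n/2$ rows and at most $n/20$ columns, so its columns are independent. Thus the eigenspace surjects onto $V_w^*$, which projects isomorphically to the unit part of $(\widehat{M}_{\tilde{w}}^{\times})_C$. Finally, the $\psi$-component of a generator of a power of $\tilde{w}$ has nonzero valuation at $\tilde{w}$.
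\end{proof}

The first assertion of the next result is a theorem of Kuz'min \cite{kuzmin}. Our argument for the second proves it as well.

\begin{proposition} \label{malnormal}
The map $\mc{G}_x \to G$ is injective for all $x \in X$. If $x \mid p$ and $y \in X$ is different from $x$, then $G_x \cap G_y = 1$.
\end{proposition}

\begin{proof}
The field $\Omega$ contains all $p$-power roots of the $S$-units of $F$. If $x \nmid p$, it follows that $\Omega_x/F_x$ has infinite residue degree and infinite ramification index, so that $\Omega_x = F_x(p)$.

Now let $x \mid p$ and $y \neq x$. Such a $y$ exists, as $G_x \neq G$. Let $Z$ be the inverse image of $G_y$ in $\mc{G}_x$. It suffices to prove that $Z = 1$. Choose a large layer $L_0$ in which $x$ and $y$ restrict to distinct primes. Let $Z_0$ be the open subgroup of $Z$ fixing $L_{0,x}$, and let $k_{\infty} \subset F_x(p)$ be its fixed field. Since $Z_0$ contains the kernel of $\mc{G}_x \to G$, we have $k_{\infty} \subset \Omega_x$.

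Let $k$ be a finite extension of $L_{0,x}$ in $k_{\infty}$. The group $\Gal(\Omega_x/k)$ is open in $G_x$, so it is the intersection of $G_x$ with an open subgroup of $U_{L_0}$. That is, $k = L_x$ for a layer $L \supset L_0$. Apply Lemma \ref{twoprimes} to the two primes of $L$ below $x$ and $y$, choosing the primes of $M$ below $x$ and $y$.

The image in $G$ of any $z \in Z_0$ lies in $G_x \cap G_y \cap U_M$. If $a \in \widehat{k}^{\times}$ corresponds to $z$ under local reciprocity, then $a$ has the same image in $U_M^{\ab}$ as some element of $\widehat{M}_y^{\times}$. By part (a) of the lemma, $a$ is torsion. We conclude that, for every $k$, the image of $Z_0$ in $\widehat{k}^{\times}$ lies in $\mu_{p^{\infty}}(k)$.

In particular, $k_{\infty}$ contains every layer $k'$ of the unramified $\zp$-extension of $k$. The image of $Z_0$ in $\widehat{k}^{\times}$ is then contained in $N_{k'/k}(\mu_{p^{\infty}}(k'))$. The groups $\mu_{p^{\infty}}(k')$ have bounded order, so this norm group is trivial for $k'$ sufficiently large. Now $Z_0^{\ab}$ is the inverse limit of the groups $\widehat{k}^{\times}$, and we have shown that its image in each is trivial. Hence the pro-$p$ group $Z_0$ is trivial. So $Z$ is finite, and $Z = 1$ because $\mc{G}_x$ is torsion-free.
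\end{proof}

To recognize the groups $G_x$, we attach to each closed subgroup $H$ of $G$ the group
$$
Q(H) = \varinjlim_{U \supset H} H^1(U,\Z/p\Z)^{\vee}.
$$
The limit runs over the open subgroups of $G$ containing $H$, with the duals of the corestrictions as transition maps. It depends only on the pair of groups $(G,H)$.

Suppose that $F$ is totally imaginary, and let $E$ be the fixed field of $H$. Set
$$
P^i(E) = \varinjlim_{L \subset E} \bigoplus_{w \in S_L} H^i(L_w,\mu_p).
$$
This group surjects onto $H^i(E_y,\mu_p)$ for each $y \in X$. By compactness of $X$, an element vanishes if its image vanishes for all $y$. The direct limit of the Poitou--Tate sequences of the layers $L \subset E$ is an exact sequence
\begin{equation} \label{pt}
H^1(H,\mu_p) \to P^1(E) \to Q(H) \to H^2(H,\mu_p) \to P^2(E).
\end{equation}
This paragraph does not require $(F,S)$ to be of global type.

\begin{proposition} \label{local}
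Let $\sigma \colon G \to G'$ be as in Theorem \ref{rigid}, with $F$ and $F'$ totally imaginary. Then $(F',S')$ is of global type, and $\sigma$ induces a bijection between the decomposition groups over $p$ in $G$ and those in $G'$.
\end{proposition}

\begin{proof}
For $H = 1$, the sequence \eqref{pt} gives $Q(1) \cong P^1(\Omega)$. Thus $Q(1)$ vanishes if and only if $\Omega_y = F_y(p)$ for every $y \in X$. This holds for $G$ by Proposition \ref{malnormal}. It therefore holds for $G'$, and all of the local groups $\mc{G}'_y$ embed in $G'$.

Fix $x \in X$ over $p$, and set $H = G_x$ and $H' = \sigma(H)$. For any prime $y$ of $\Omega'$ over $S'$, the group $H' \cap G'_y$ is closed in each of two local groups. It is open in $H'$ if and only if it is open in $G'_y$, since both conditions say that $H^2(H' \cap G'_y,\Z/p\Z) \neq 0$. If $G'_y$ were open in $G'$, this would force $H'$ to be open in $G'$, which it is not. So $(F',S')$ is of global type.

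We next show that $Q(H) = 0$. Let $E$ be the fixed field of $H$. For $y \neq x$ in $X$, Proposition \ref{malnormal} gives $E_y = F_y(p)$, so $H^i(E_y,\mu_p) = 0$ for $i = 1, 2$. In these degrees, the second map in
$$
H^i(H,\mu_p) \to P^i(E) \to H^i(E_x,\mu_p)
$$
is thus injective. The composite is an isomorphism, since $H \cong \mc{G}_x$ and $E_x = F_x$. The first map is then an isomorphism, and \eqref{pt} gives $Q(H) = 0$.

It follows that $Q(H') = 0$. By \eqref{pt}, the nonzero group $H^2(H',\mu_p)$ injects into $P^2(E')$, where $E'$ is the fixed field of $H'$. Hence $H^2(E'_y,\mu_p) \neq 0$ for some $y$. For this $y$, the group $H' \cap G'_y$ is open in $G'_y$, and so it is open in $H'$ as well.

Proposition \ref{malnormal} implies that $hH'h^{-1} \cap H' = 1$ for all $h \notin H'$. For $h \in G'_y$, this intersection contains an open subgroup of $G'_y$, so $G'_y \subset H'$. As an open subgroup of $H'$, the group $G'_y$ has abelianization of rank at least $2$, and so $y \mid p$. We may now apply Proposition \ref{malnormal} to $G'_y$ in the same way, which gives $H' \subset G'_y$. Thus $\sigma(G_x) = G'_y$. The same argument for $\sigma^{-1}$ completes the proof.
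\end{proof}

\section{The proofs} \label{secproofs}

We keep the notation of Section \ref{secdecomp}. For a large layer $L$, call $\lambda \in \mc{H}(L)$ \emph{general} if it is primitive and nonzero on every decomposition group over $p$. The logarithm of the cyclotomic character has the latter property. By this and \eqref{subfield}, the general elements form the complement of finitely many proper subspaces of $\mc{H}(L)$. Note also that
\begin{equation} \label{small}
s(L) \le [L:\Q]^2/20 < r_2(L)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{rigid}]
For a layer $L$, let $L'$ be the fixed field of $\sigma(U_L)$. Let $\sigma_* \colon \mc{H}(L) \to \mc{H}(L')$ be the isomorphism $\lambda \mapsto \lambda \circ \sigma^{-1}$. We consider only those large layers for which $L'$ is totally imaginary, and these are cofinal. Proposition \ref{local} applies to the restriction of $\sigma$ to $U_L$.

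Let $\lambda \in \mc{H}(L)$ be general with image $\zp$, and set $\lambda' = \sigma_*\lambda$. If $M$ is the fixed field of $\ker \psi_j$, then $M'$ is that of $\ker \psi'_j$. The map $\sigma$ induces an isomorphism $U_M^{\ab} \to U_{M'}^{\ab}$. It is compatible with the actions of $\Gal(M/L)$ and $\Gal(M'/L')$, and it matches the decomposition groups over $p$.

For large $j$, the character $\psi_j$ is nontrivial on all decomposition groups over $p$ in $U_L$, and so the same holds for $\psi'_j$. By Lemma \ref{decinert}, the configurations of $\psi_j$ and $\psi'_j$ are isomorphic. In view of \eqref{small}, Theorem \ref{finitetorelli} gives an isomorphism $\alpha \colon L \to L'$ with $\alpha_*\lambda = \sigma_*\lambda$.

Every general element is a multiple of one with image $\zp$. So the general elements are covered by the subspaces $\ker(\alpha_* - \sigma_*)$, as $\alpha$ runs over the finitely many isomorphisms $L \to L'$. A $\qp$-vector space is not a finite union of proper subspaces. Hence there is an isomorphism $\alpha_L \colon L \to L'$ with
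\begin{equation} \label{alphaL}
(\alpha_L)_* = \sigma_* \quad \text{on } \mc{H}(L).
\end{equation}

Two embeddings of $L$ in $\qb$ that have the same effect on a primitive element of $\mc{H}(L)$ are equal. It follows that $\alpha_L$ is determined by \eqref{alphaL}. Since $\sigma_*$ commutes with restriction, it also follows that $\alpha_M|_L = \alpha_L$ whenever $L \subset M$. The maps $\alpha_L$ therefore define an isomorphism $\alpha \colon \Omega \to \Omega'$.

If $L$ is Galois over $F$ and $g \in G$, then $\sigma_*(g\lambda) = \sigma(g)\sigma_*\lambda$ for all $\lambda \in \mc{H}(L)$. Taking $\lambda$ primitive, we find that $\alpha g = \sigma(g)\alpha$ on $L$, and hence on $\Omega$. Any isomorphism with this property satisfies \eqref{alphaL}, so $\alpha$ is unique.

Taking invariants gives $\alpha(F) = F'$. The set $S$ consists exactly of the finite primes that ramify in $\Omega$, and likewise for $S'$, so $\alpha(S) = S'$. Finally, every automorphism of $F$ preserving $S$ extends to $\Omega$, uniquely up to $G$. This gives the description of $\Out(G)$.
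\end{proof}

For Theorem \ref{nodiscrete}, suppose that $G$ is of global type and is the pro-$p$ completion of a finitely generated group $\Delta$. For a layer $L$, let $\Delta_L$ be the inverse image of $U_L$ in $\Delta$. It is finitely generated, and its pro-$p$ completion is $U_L$. Thus $U_L^{\ab} = \Delta_L^{\ab} \otimes \zp$, which gives $(U_L^{\ab})_C$ a $\Q$-structure. We will use the fact, familiar from the theory of characteristic varieties, that the cohomology jump loci of a finitely generated group are algebraic.

\begin{lemma} \label{rational}
If $L$ is large and $w \mid p$, then the span of the decomposition group at $w$ in $(U_L^{\ab})_C$ is defined over $\Q$.
\end{lemma}

\begin{proof}
Set $n = [L:\Q]$ and $\mc{H}_w = \mc{H}_{\{w\}}(L)$. Let $A \subset \Delta_L^{\ab}$ be the subgroup on which all elements of $\mc{H}_w$ vanish. It suffices to show that every element of $\mc{H}(L)$ that vanishes on $A$ lies in $\mc{H}_w$.

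Let $T$ be the set of $v \in S_L$ such that all elements of $\mc{H}_w$ vanish on the decomposition group at $v$. By Lemma \ref{twoprimes} for the set $\{w\}$, there is a primitive $\lambda \in \mc{H}_w$ with image $\zp$ that is nonzero on the decomposition groups at $S_L - T$. Take $\psi = \psi_j$ with $j$ so large that part (b) of that lemma holds and that $T$ is exactly the set of primes in $S_L$ at which $\psi$ is locally trivial.

Let $\chi$ be the $p$-adic cyclotomic character. For $\xi \in \mc{H}(L)$ near $0$, consider the nontrivial character
$$
\rho_{\xi} = \chi \psi^{-1} \exp(\xi)
$$
of $U_L$, with values in $K = \qp(\zeta_j)$. Let $z(\xi)$ be the dimension of the space of continuous $1$-cocycles $U_L \to K(\rho_{\xi})$. The Euler characteristic formula gives
$$
z(\xi) = 1 + n/2 + \dim H^2(U_L,K(\rho_{\xi})).
$$
By Kummer theory, $H^1(U_L,K(\rho_0))$ is the $\psi$-eigenspace of $\mc{O}_{M,S}^{\times} \otimes K$, where $M$ is the fixed field of $\ker \psi$. So $z(0) = 1 + n/2 + |T|$.

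If $\xi \in \mc{H}_w$ is near $0$, then $\psi^{-1}\exp(\xi)$ is nontrivial, but it is locally trivial at $T$. By Poitou--Tate duality, $H^2(U_L,K(\rho_{\xi}))$ then surjects onto $\bigoplus_{v \in T} H^2(L_v,K(1))$. Therefore
\begin{equation} \label{jump}
z(\xi) \ge z(0) \quad \text{for all } \xi \in \mc{H}_w \text{ near } 0.
\end{equation}

For a continuous finite-dimensional $K$-representation of $U_L$, restriction identifies the continuous $1$-cocycles on $U_L$ with all $1$-cocycles on $\Delta_L$. Indeed, a cocycle on $\Delta_L$ takes values in a stable lattice, so it defines a homomorphism to the pro-$p$ semidirect product of that lattice with $U_L$. Next, the cocycles attached to a character of $\Delta_L$ are the solutions of a linear system in their values on a finite generating set. The coefficients are obtained by evaluating fixed elements of $\Z[\Delta_L^{\ab}]$ at the character. This ring is noetherian, so finitely many equations suffice.

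Consequently, the characters $\eta \in \Hom(\Delta_L,C^{\times})$ for which $\rho_0\eta$ has at least $z(0)$ independent cocycles form a Zariski closed set. By \eqref{jump}, this set contains the exponential of a lattice in $\mc{H}_w$. The Zariski closure of that subgroup is the group of all characters trivial on $A$.

Now let $\xi \in \mc{H}(L)$ vanish on $A$. We have just shown that $z(t\xi) \ge z(0)$ for all small $t \in \qp$. The linear system for $\rho_{t\xi}$ has coefficients that are convergent power series in $t$, and its rank never exceeds its rank at $t = 0$. Its rank is thus constant near $0$, and every solution at $t = 0$ extends to a power series solution. Reducing modulo $t^2$, we see that every class in $H^1(U_L,K(\rho_0))$ lifts to the representation $\rho_0(1+t\xi)$ over $K[t]/(t^2)$. In other words, every such class has zero cup product with $\xi$.

At $w$ we have $\rho_0 = \chi$, and Lemma \ref{twoprimes}(b) says that $H^1(U_L,K(\rho_0))$ surjects onto $H^1(L_w,K(1))$. By local duality, $\xi$ vanishes on the decomposition group at $w$, as required.
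\end{proof}

\begin{proof}[Proof of Theorem \ref{nodiscrete}]
Suppose that $\Delta$ exists. Let $L$ be large, and let $\lambda \in \mc{H}(L)$ be general with image $\zp$. Choose $\psi = \psi_j$ to be nontrivial on all decomposition groups over $p$ and such that $V = \Ind_{G_L}^{G_{\Q}} \psi$ is irreducible. Let $M$ be the fixed field of $\ker \psi$.

The group $\Gal(M/L) = \Delta_L/\Delta_M$ preserves the $\Q$-structure on $(U_M^{\ab})_C$, so its eigenspaces are defined over $\qb$. By Lemma \ref{rational} for $M$ and Lemma \ref{decinert}, the configuration of $\psi$ is defined over $\qb$. But $d^+(V)d^-(V) = r_2(L)^2 > s(L)$ by \eqref{small}, which contradicts Proposition \ref{detect}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
Theorems \ref{rigid} and \ref{nodiscrete} show that (a) implies (b) and (c). If (a) fails, then $G = G_x$ for some $x \mid p$ by Lemma \ref{half}. By Wingberg's theorem \cite[Section 10.9]{nsw}, the group $G$ is then the free pro-$p$ product of a free pro-$p$ group and the local groups $\mc{G}_v$ at the primes $v \in S$ not below $x$. By Demushkin's theorem \cite[Sections 3.9 and 7.5]{nsw}, each $\mc{G}_v$ has generators $x_1, \ldots, x_d$ and a single relation
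$$
x_1^q[x_1,x_2]\cdots[x_{d-1},x_d].
$$
Here $q$ is a power of $p$ and $[a,b] = a^{-1}b^{-1}ab$, with $d \ge 4$ if $v \mid p$ and $d = 2$ otherwise. So (c) fails.

If the free factor is nontrivial, raise one of its generators to the power $1+p$. If there is a factor with $d \ge 4$, replace its generator $x_3$ by $x_4x_3$. Either operation defines an automorphism of $G$ that has infinite order on $G^{\ab}$.

In the remaining case, $G$ is a free product of groups $\mc{G}_v \cong \zp(1) \rtimes \zp$ with $v \nmid p$. There are at least two factors, since $G^{\ab}$ has rank at least $2$. Map $G$ to $\zp \rtimes \zp^{\times}$ by sending a generator of each inertia group to $(1,1)$ and a Frobenius element at each $v$ to $(0,Nv)$. For $a \in \zp^{\times}$, raising the first inertia generator to the power $a$ defines an automorphism of $G$. For $a \neq 1$, it does not preserve the kernel of our map, so it is not inner. Thus (b) fails in every case.
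\end{proof}

\begin{proof}[Proof of Corollary \ref{profinite}]
Suppose that $S$ contains the primes over $p$. The class numbers of the fields $\Q(\mu_{p^m})$ tend to infinity, so we may choose one with class number at least $3$. Its prime over $p$ is principal, hence splits completely in its Hilbert class field. Let $F$ be the compositum of that Hilbert class field with $K$. Then $F/K$ is unramified outside $S$, and every prime of $F$ over $p$ has local degree at most $\frac{1}{3}[F:\Q]$. By Lemma \ref{half}, the field $F$ and its primes over $S$ form a pair of global type.

If the group in the statement were the profinite completion of a finitely generated group, the same would be true of the open subgroup fixing $F$. The maximal pro-$p$ quotient of that subgroup would then contradict Theorem \ref{nodiscrete}.
\end{proof}

\renewcommand{\baselinestretch}{1}
\end{document}
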